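\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=28mm,headheight=14pt]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\one}{\mathbf1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
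\newcommand{\sA}{\mathsf A}
\newcommand{\ba}{\mathbf a}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\proofstep}[2]{\par\addvspace{0.5\baselineskip}\noindent\textbf{Step~#1. #2}\enspace\ignorespaces}

\title[Nilpotent bilinear averages and triple averages]{Pointwise convergence of bilinear ergodic averages for nilpotent groups, and of triple ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S,Q$ be invertible probability-preserving transformations generating a virtually nilpotent group. We show that
$$
\frac1N\sum_{n=1}^N F(S^nx)G(Q^nx)
$$
converges almost everywhere whenever $F\in L^p$, $G\in L^q$ and $1/p+1/q\le1$. For bounded inputs and every $\rho>2$, the pointwise $\rho$-variation has finite moments of all orders. Among finitely generated solvable groups the hypothesis on the group is optimal. The proof factors the averages through ridge regression and uses no heat flow.

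We also pass from two functions to three for powers of one transformation: the averages $\frac1N\sum_{n\le N}F_1(T^{a_1n}x)F_2(T^{a_2n}x)F_3(T^{a_3n}x)$ of bounded functions converge almost everywhere in every invertible probability-preserving system.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivations}

Let $S$ and $Q$ be invertible measure-preserving transformations of a probability space $(X,\cB,\mu)$. This paper concerns the almost-everywhere behavior of
\begin{equation}\label{eq:B}
 B_N(F,G)(x)=\frac1N\sum_{n=1}^N F(S^nx)G(Q^nx)
\end{equation}
and of its analogue with three functions.

Convergence in norm is well understood. Conze and Lesigne~\cite{CL} treated commuting pairs, and Bergelson and Leibman~\cite{BL02} pairs that generate a nilpotent group. Host and Kra~\cite{HK} allowed any number of powers of one transformation, Tao~\cite{Tao} any number of commuting transformations, and Walsh~\cite{Walsh} polynomial sequences in a nilpotent group. The Furstenberg--Bergelson--Leibman conjecture predicts almost-everywhere convergence in the generality of Walsh's theorem.

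Bourgain~\cite{Bourgain} proved that \eqref{eq:B} converges almost everywhere when $S,Q$ are powers of one transformation; see Becker and Durcik~\cite{BD} for variation estimates in that case. Polynomial iterates of distinct degrees are covered by \cite{KMT,KMPWW}. Arbitrary commuting pairs were settled in October 2026, in a Lean formalization by van Doorn, Durcik, Roos, Slav\'ikov\'a and Thiele~\cite{Lean} and by Guo, Xiao and Zhang~\cite{GXZ}. Both proofs rest on matrix energies and Gaussian estimates, which \cite{GXZ} adapts from the work \cite{OAIann} on the triangular Hilbert transform. The paper \cite{GXZ} also bounds the $L^1$ norm of the $\rho$-variation, $\rho>2$, for two smooth averaging kernels.

That theorem has two restrictions. The first is commutativity. As recorded in \cite{KKS}, the only known noncommutative case of the conjecture is due to Ionescu, Magyar, Mirek and Szarek~\cite{IMMS}, and it concerns one function and groups of step two. The second is the number of functions. With three linear iterates, convergence has been known only under hypotheses on the system, even for powers of one transformation. Huang, Shao and Ye~\cite{HSY} proved it for distal systems, and \cite{OAImix} proves it for mixing systems. The related trilinear Hilbert transform is bounded in \cite{OAItri}.

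\subsection{Main results}

We first replace commutativity by virtual nilpotence, of any step.

\begin{theorem}\label{thm:main}
Suppose that $S,Q$ generate a virtually nilpotent group. If $1\le p,q\le\infty$, $1/p+1/q\le1$, $F\in L^p(\mu)$ and $G\in L^q(\mu)$, then $B_N(F,G)$ converges almost everywhere as $N\to\infty$.
\end{theorem}

This contains the main theorem of \cite{GXZ}; Remark~\ref{rem:noninv} deals with noninvertible maps. The exponents are optimal by \cite[Proposition~7.1]{GXZ}, and the class of groups is optimal in the sense of Corollary~\ref{cor:solvable}.

The proof is quantitative. For a sequence $A=(A_N)$, let $J_\delta(A)$ be its number of $\delta$-jumps, that is, the supremum of the number of pairs $N_1<N_1'\le N_2<N_2'\le\cdots$ with $|A_{N_i'}-A_{N_i}|>\delta$. Let $V^\rho(A)$ be the supremum of $(\sum_i|A_{N_{i+1}}-A_{N_i}|^\rho)^{1/\rho}$ over $N_1<N_2<\cdots$.

\begin{theorem}\label{thm:jump}
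Let $S,Q$ be as in Theorem~\ref{thm:main}, and let $|F|,|G|\le1$. For $1\le p<\infty$, $0<\delta\le1$ and $\rho>2$,
$$
 \|J_\delta(B(F,G))\|_{L^p}\le C_p\,\delta^{-2}\log^2(2/\delta),\qquad
 \|V^\rho(B(F,G))\|_{L^p}\le C_{p,\rho}.
$$
The constants depend otherwise only on the group.
\end{theorem}

The condition $\rho>2$ is already needed for a single function; see \cite{JW}. Our last theorem has three functions and no hypothesis on the system.

\begin{theorem}\label{thm:triple}
Let $T$ be an invertible measure-preserving transformation of $(X,\cB,\mu)$, and let $a_1,a_2,a_3\in\Z$. If $F_j\in L^{p_j}(\mu)$ and $1/p_1+1/p_2+1/p_3\le1$, then
$$
 \frac1N\sum_{n=1}^NF_1(T^{a_1n}x)F_2(T^{a_2n}x)F_3(T^{a_3n}x)
$$
converges almost everywhere as $N\to\infty$.
\end{theorem}

These results fall short of the full conjecture. We do not prove convergence for three arbitrary commuting transformations, for four or more functions, or for polynomial iterates. The central estimate behind Theorem~\ref{thm:triple}, Proposition~\ref{prop:grid}, does hold for three commuting shifts, but our reduction to finitely many scales is one-dimensional.

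\subsection{Proof outline of the main results}

\proofstep{1}{Factor the inner products.}
On an orbit, $B_N$ is the inner product of two vectors, one carried by a segment of an $S$-orbit and one by a segment of a $Q$-orbit. We regress both on a common family of functions, with penalty $\lambda|c|^2$ on the coefficients. The resolvent identity turns the inner product into a sum over dyadic $\lambda$ of scalar products of coefficient vectors. Each coefficient vector belongs to one segment, and convexity shows that it rarely jumps as the segment shrinks.

\proofstep{2}{Discard small $\lambda$.}
The family is built greedily, as in the weak regularity lemma \cite{FK}, so that for small $\lambda$ most nearby coefficient vectors are almost orthogonal. When $S$ and $Q$ do not commute, few nearby segments actually meet. We pass to those that do by counting words of bounded length. High powers of $TT^*$ and Waring-type counts play a similar role, in step two, in \cite{IMMS,IMMS2}. The comparison of averages with dyadic ones follows \cite{JKRW}, and the treatment of boundaries follows the random-grid method \cite{NTV}.

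\proofstep{3}{Three functions at $m$ scales.}
Consider $r^3$ triple averages arranged in an $r\times r^2$ grid. We eliminate functions as in \cite{Tao,Walsh}, but sparsely, and approximate all the averages by martingales chosen by a message of about $r^2\log^Cm$ bits. For $r$ a large power of $\log m$, such a message is too short to make many of the martingales rise and fall at different times. Counting messages against tests comes from lower bounds for simultaneous communication \cite{BGKL}.

\proofstep{4}{Reduce to few scales.}
A stopping-time decomposition, with polynomial truncation as in \cite{Gowers}, splits the functions into structured pieces. By the quasi-polynomial $U^3$ inverse theorem, the averages of each piece move at so few scales that the loss in Step~3 is affordable.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects notation and standard tools. Sections~\ref{sec:words}--\ref{sec:jumps} prove Theorem~\ref{thm:jump}. Sections~\ref{sec:grid}--\ref{sec:triple} are independent of them and prove Theorem~\ref{thm:triple} for bounded functions. Section~\ref{sec:ext} treats unbounded functions and gives applications.

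\section{Preliminaries}\label{sec:prelim}

We write $e(t)=e^{2\pi it}$, $\|t\|_\T$ for the distance from $t$ to $\Z$, and $|E|$ for cardinality. For finite $K$, the space $L^2(K)$ has the normalized inner product $\langle\cdot,\cdot\rangle_K$, and $\langle u\rangle_K$ is the mean of $u$. The constants $C,c>0$, and those implied by $\lesssim$ and $O(\cdot)$, may depend on the step of the group in Sections~\ref{sec:words}--\ref{sec:jumps} and on $a_1,a_2,a_3$ in Sections~\ref{sec:grid}--\ref{sec:triple}. By splitting into real and imaginary parts, we take all inputs real.

\subsection{Dyadic intervals and transference}

A dyadic interval of \emph{generation} $n\ge0$ is a set $[j2^n,(j+1)2^n)\cap\Z$. The one containing $k$ is $K_n(k)$, and $3K$ is the union of $K$ and its two neighbors. By the maximal inequality we mean the weak $(1,1)$ inequality of Hardy and Littlewood on $\Z$.

\begin{lemma}\label{lem:carleson}
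Let $x_K\ge0$ be attached to the dyadic subintervals of a dyadic interval $K_0$, with $\sum_{K'\subseteq K}|K'|x_{K'}\le M|K|$ for all $K$. Then $Z(k)=\sum_{K\ni k}x_K$ satisfies $\langle Z^p\rangle_{K_0}\le p!M^p$ for all integers $p\ge1$. In particular $\langle e^{Z/2M}\rangle_{K_0}\le2$.
\end{lemma}
\begin{proof}
Bound $Z(k)^p$ by $p!\sum_{K_1\supseteq\dots\supseteq K_p\ni k}x_{K_1}\cdots x_{K_p}$, and sum over $k,K_p,\dots,K_1$ in this order.
\end{proof}

We use Calder\'on's transference in the following form.

\begin{lemma}\label{lem:transfer}
Let $A=(A_N)$ be a finite sequence of measurable functions on $X$, and $(T_\gamma)_{\gamma\in E}$ a finite family of measure-preserving maps. Suppose that each $N$ is declared good for at least $\frac78|E|$ elements $\gamma$. Suppose also that, for almost every $x$ and all but $\varepsilon|E|$ elements $\gamma$, the sequence $A_N(T_\gamma x)$ restricted to the $N$ that are good for $\gamma$ has at most $n$ $\delta$-jumps. Then $\mu\{J_\delta(A)>2n\}\le2\varepsilon$.
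\end{lemma}
\begin{proof}
Fix a point $y$ and a list of more than $2n$ jumps of $A(y)$. On average over $\gamma$, at most a quarter of them have an endpoint that is not good. So for at least half of the $\gamma$, more than $n$ of them have two good endpoints. Integrate in $y$, and substitute $y=T_\gamma x$ for each $\gamma$.
\end{proof}

\subsection{The free nilpotent group}

Let $\fg=\fg_1\oplus\dots\oplus\fg_s$ be the free $s$-step nilpotent real Lie algebra on $X_1,X_2$. The elements $S=\exp X_1$ and $Q=\exp X_2$ generate the free $s$-step nilpotent group $\Gamma$. We use its right-invariant word metric, with balls $B(\gamma,R)$, and abbreviate $B(1,R)$ to $B(R)$. By \cite{Bass}, $|B(R)|$ is comparable to $R^d$ for $R\ge1$, where $d=\sum_jj\dim\fg_j$.

Fix $\eta_0>0$ with $\eta_0|B(3R)|\le|B(R)|/16$ for all $R$. Christ's dyadic cubes \cite[Theorem~11]{Christ}, taken at sizes comparable to a large multiple of $2^m$, give partitions $\cC_m$ of $\Gamma$, $m\ge0$, each refining the next. Every \emph{cell} $P\in\cC_m$ satisfies
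\begin{equation}\label{eq:cells}
 \operatorname{diam}P\lesssim2^m,\qquad |P|\gtrsim2^{md},\qquad
 |\{\gamma\in P:B(\gamma,2^m)\not\subseteq P\}|\le\eta_0|P|.
\end{equation}
Thus a set of diameter $O(2^m)$ meets $O(1)$ cells of $\cC_m$.

Let $h:\Gamma\to\Z$ be the homomorphism with $h(S)=h(Q)=1$. The \emph{$S$-segment} of generation $m$ through $\gamma$ is
$$
 \sigma^S_m(\gamma)=\{S^n\gamma:\ h(\gamma)+n\in K_m(h(\gamma))\}.
$$
It is mapped bijectively by $h$ onto a dyadic interval. Averaging over these segments is an orthogonal projection $E_m^S$ on $\ell^2(\Gamma)$. We define $\sigma_m^Q$ and $E_m^Q$ in the same way.

\section{Words of bounded length}\label{sec:words}

We begin with a standard form of Weyl's inequality.

\begin{lemma}\label{lem:weyl}
Let $j\le s$. Let $y_1,y_1',\dots,y_j,y_j'$ be independent, with $y_i,y_i'$ uniform on an interval of between $M$ and $2M$ integers. If $\E\,e(\varphi\prod_i(y_i-y_i'))\ge\kappa>0$, then $\|q\varphi\|_\T\lesssim\kappa^{-C}M^{-j}$ for some $1\le q\lesssim\kappa^{-C}$.
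\end{lemma}
\begin{proof}
For $j=1$, sum the geometric series. For $j\ge2$ we may assume $M\ge C\kappa^{-C}$, since otherwise $q=1$ works. Condition on $n=y_j-y_j'$. For $\gtrsim\kappa M$ integers $1\le n\le2M$, the mean with $j-1$ factors and frequency $n\varphi$ is at least $\kappa/2$. By induction and pigeonholing, a single $q'\lesssim\kappa^{-C}$ satisfies $\|nq'\varphi\|_\T\lesssim\kappa^{-C}M^{1-j}$ for $\gtrsim\kappa^CM$ of them. Now apply Vinogradov's lemma \cite[Lemma~3.2]{GTnil} to $\psi=q'\varphi$. It states that if $\|n\psi\|_\T\le\varepsilon$ for at least $\delta M\ge2$ integers $n\in[1,M]$, with $4\varepsilon\le\delta<1/2$, then $\|q\psi\|_\T\lesssim\delta^{-C}\varepsilon/M$ for some $1\le q\lesssim\delta^{-C}$.
\end{proof}

\begin{proposition}\label{prop:words}
There is $k=k(s)$ such that, for all $\gamma\in\Gamma$ and integers $N\ge1$, the equation $S^{n_1}Q^{n_2}\cdots S^{n_{2k-1}}Q^{n_{2k}}=\gamma$ has $O(N^{2k-d})$ integer solutions with $|n_i|\le N$.
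\end{proposition}

\begin{proof}
Choose a basis $(Z_{j,a})_a$ of each $\fg_j$ consisting of iterated brackets of $X_1,X_2$. The logarithm of the word is $\sum W_{j,a}(n)Z_{j,a}$, where $W_{j,a}$ is a homogeneous polynomial of degree $j$ with rational coefficients. Let $q_0$ be a common denominator.

Let $L=L(s)$ be large. The group commutator modelled on $Z_{j,a}$, with exponents $x_1,\dots,x_j$, has logarithm $x_1\cdots x_jZ_{j,a}$ modulo higher layers. Multiply $L$ such commutators. For large $k$ this gives a linear map $\Lambda_{j,a}:\Z^{jL}\to\Z^{2k}$, with coordinates of the form $0$ or $\pm x_{i,l}$, such that
\begin{equation}\label{eq:diag}
 W_{j,a'}(\Lambda_{j,a}x)=\one_{a=a'}\sum_{l=1}^Lx_{1,l}\cdots x_{j,l}.
\end{equation}
Take $n=n^0+\sum_{j,a}\Lambda_{j,a}x^{j,a}$ with independent terms, $n^0$ uniform on $[-CN,CN]^{2k}$ and $x^{j,a}$ uniform on $[1,N]^{jL}$. Every point of $[-N,N]^{2k}$ has probability $\gtrsim N^{-2k}$. By Fourier inversion it suffices to prove
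$$
 \int_{\T^{\dim\fg}}|\Sigma(\theta)|\,d\theta\lesssim N^{-d},\qquad
 \Sigma(\theta)=\E\,e\Bigl(\sum_{j,a}q_0\theta_{j,a}W_{j,a}(n)\Bigr).
$$
Put $H_{j,a}=\min_{q\ge1}\max(q,N^j\|q\theta_{j,a}\|_\T)\in[1,N^j]$ and $H=\max H_{j,a}$. The set where $H\le H_0$ has measure $\lesssim H_0^{2\dim\fg}N^{-d}$. So it is enough to show $|\Sigma(\theta)|\lesssim_LH^{-cL}$ with $c$ independent of $L$.

Let $A=2s(1+\dim\fg)$, choose $(j,a)$ maximizing $H_{j,a}^{A^j}$, and put $J=H_{j,a}$ and $\Delta=J^{1/A}$. Then $H\le J^{A^s}$, and $H_{i,a'}\le\Delta$ for $i>j$. Hence there is $q\le\Delta^{\dim\fg}$ such that each $\theta_{i,a'}$ with $i>j$ lies within $\Delta N^{-i}$ of $q^{-1}\Z$. Note that $(q\Delta)^s\le J^{1/2}$, so $M=\lfloor N/(q\Delta)\rfloor\ge1$.

Condition on everything except $x=x^{j,a}$. Split the range of each coordinate into progressions of difference $q$ and length between $M$ and $2M$. On a product of these, write $x=x^0+qy$ with $1\le y_{i,l}\le2M$. By \eqref{eq:diag}, the layers $i\le j$ contribute the phase
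$$
 \varphi\sum_{l=1}^Ly_{1,l}\cdots y_{j,l}+(\text{degree less than }j),\qquad\varphi=q_0q^j\theta_{j,a}.
$$
Modulo one and up to a constant, the layers $i>j$ contribute a polynomial in $y/2M$ with coefficients $O_L(1)$. Expand its exponential in a power series, whose coefficients have absolute sum $O_L(1)$, and fix one monomial.

Suppose $j\ge2$. Apart from the main term, every factor omits one of the $j$ groups of variables $(y_{i,l})_l$. After $j$ applications of Cauchy--Schwarz, the $2^j$-th power of the modulus of the mean is at most
$$
 \prod_{l=1}^L\E\,e\Bigl(\varphi\prod_i(y_{i,l}-y'_{i,l})\Bigr).
$$
If one of these nonnegative factors equals $\kappa>0$, Lemma~\ref{lem:weyl} gives $J\lesssim_L\kappa^{-C}(q\Delta)^j\le\kappa^{-C}J^{1/2}$. So each factor is $O_L(J^{-c})$. If $j=1$, partial summation bounds the mean by $O_L((M\|\varphi\|_\T)^{-L})$, and the definition of $J$ gives $M\|\varphi\|_\T\gtrsim J^{1/2}$ unless $J=O_L(1)$. In both cases $|\Sigma(\theta)|\lesssim_LJ^{-cL}$, as required.
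\end{proof}

\begin{lemma}\label{lem:smooth}
Let $b$ be a finitely supported map from $\Gamma$ to a Euclidean space, constant on $Q$-segments of generation $i$, with $b(\gamma)\cdot b(\gamma')\ge0$ for all $\gamma,\gamma'$. With $k$ as above,
$$
 \|E_i^Sb\|_{\ell^2}^2\lesssim\|b\|_{\ell^2}^{2-2/k}\Bigl(2^{-id}\Bigl|\sum_\gamma b(\gamma)\Bigr|^2\Bigr)^{1/k}.
$$
\end{lemma}
\begin{proof}
The operator $\Pi=E_i^QE_i^SE_i^Q$ is positive semidefinite, and the left side is $\langle\Pi b,b\rangle$. By the spectral theorem and H\"older's inequality this is at most $\|b\|^{2-2/k}\langle\Pi^kb,b\rangle^{1/k}$. Now $\langle\Pi^kb,b\rangle=\langle(E_i^SE_i^Q)^kb,b\rangle$, and the kernel of $(E_i^SE_i^Q)^k$ is nonnegative and $O(2^{-id})$ by Proposition~\ref{prop:words}.
\end{proof}

\section{A maximal inequality for scalar products}\label{sec:max}

Fix integers $1\le t\le m_1$ and numbers $R\ge2^{m_1}$, $M\ge1$ and $0<\eta<1$. A family $(\alpha_m)_{t\le m\le m_1}$ of maps from $\Gamma$ to the unit ball of a Euclidean space is \emph{$S$-admissible} if the following hold.
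\begin{enumerate}[label=(\roman*)]
\item Each $\alpha_m$ is constant on $S$-segments of generation $m$ and vanishes outside $B(2R)$.
\item $\|\sum_{\gamma\in U}\alpha_m(\gamma)\otimes\alpha_m(\gamma)\|_\HS\le\eta2^{md}$ for every ball $U$ of radius $2^m$.
\item For each tolerance $0<\kappa<1$ there are unions $Z_m$ of $S$-segments of generation $m$, $t\le m<m_1$, with $\sum|Z_m|\le M\kappa^{-2}R^d$, such that $|\alpha_m-\alpha_i|\le\kappa$ outside $Z_{[i,m)}=Z_i\cup\dots\cup Z_{m-1}$ whenever $i\le m$.
\end{enumerate}
The definition of $Q$-admissible is symmetric.

\begin{proposition}\label{prop:max}
If $\alpha$ is $S$-admissible and $\beta$ is $Q$-admissible, with values in the same space, then
$$
 |\{\gamma:\max_m|\alpha_m(\gamma)\cdot\beta_m(\gamma)|>\kappa\}|\lesssim M\kappa^{-4}\eta^cR^d\qquad(0<\kappa<1).
$$
\end{proposition}

\begin{proof}
Put $Y_m=\|E^S_m(\beta_m\otimes\beta_m)\|_\HS$. We first show that
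\begin{equation}\label{eq:Y}
 |\{\max_mY_m>6y\}|\lesssim My^{-5}\eta^{1/k^2}R^d\qquad(0<y<1).
\end{equation}

\proofstep{1}{Marked cells.}
Let $Z_i$ be the sets for $\beta$ with tolerance $y$, and put $\theta=\eta^{1/k}$. Descending from generation $m_1-1$ to $t$, call $P\in\cC_i$ a stopping cell if
$$
 \sum_{i\le i'<i^+}|Z_{i'}\cap P|>\theta2^{id}.
$$
Here $i^+>i$ is the generation of the nearest stopping ancestor of $P$, or $m_1$ if there is none. Each pair $(\gamma,i')$ is counted for at most one stopping cell. Mark the cells of $\cC_t$ that meet $B(3R)$, and the cells of $\cC_i$ within distance $2^i$ of a stopping cell of $\cC_{i-1}$. Then
\begin{equation}\label{eq:marked}
 \sum_i\sum_{P\in\cC_i\text{ marked}}2^{id}\lesssim\theta^{-1}My^{-2}R^d.
\end{equation}

\proofstep{2}{Bad segments.}
Let $P\in\cC_i$ be marked. Let $P^S$ be the union of the $S$-segments of generation $i$ meeting $P$, and $U$ the union of the $Q$-segments of generation $i$ meeting $P^S$. The set $U$ lies within distance $2^{i+1}$ of $P$ and meets at most $C_0$ cells of $\cC_i$. Let $m(P)$ be the largest $m\in[i,m_1]$ with $|U\cap Z_{[i,m)}|\le C_0\theta2^{id}$, and put $Z(P)=U\cap Z_{[i,m(P))}$.

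Call an $S$-segment of generation $i$ in $P^S$ bad if $Y_i>y$ or $E_i^S\one_{Z(P)}>y$ on it. Apply Lemma~\ref{lem:smooth} to $\one_U\beta_i\otimes\beta_i$, using (ii), and to $\one_{Z(P)}$. It shows that the bad segments in $P^S$ cover $\lesssim y^{-2}(\eta^{2/k}+\theta^{1+1/k})2^{id}$ points. By \eqref{eq:marked}, the union $\Omega$ of all bad segments has size $\lesssim My^{-4}\eta^{1/k^2}R^d$.

\proofstep{3}{Proof of \eqref{eq:Y}.}
Let $\sigma$ be an $S$-segment of generation $m$ meeting $B(2R)$. Partition it into the maximal subsegments that meet a marked cell of their own generation; all subsegments of generation $t$ do so. Let $\sigma'$ be one of these, meeting the marked cell $P\in\cC_i$.

No stopping cell of a generation $i'\in[i,m)$ meets the corresponding set $U$. Otherwise the ancestor of $P$ in $\cC_{i'+1}$ would be marked, contrary to the maximality of $\sigma'$. So each cell of $\cC_i$ meeting $U$ contains at most $\theta2^{id}$ points of $Z_{[i,m)}$, and $m\le m(P)$. Outside $Z_{[i,m)}$ we have $\|\beta_m\otimes\beta_m-\beta_i\otimes\beta_i\|_\HS\le2y$. If $\sigma'$ is not bad, the mean of $\beta_m\otimes\beta_m$ over $\sigma'$ therefore has norm at most $5y$. Hence $Y_m\le5y+E_m^S\one_\Omega$, and the maximal inequality along $S$-orbits gives \eqref{eq:Y}.

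\proofstep{4}{Conclusion.}
Let now $Z_m,Z_m'$ be the sets for $\alpha,\beta$ with tolerance $\kappa/4$. Let $Z_{m_1}$ be the union of the $S$-segments of generation $m_1$ meeting $B(2R)$, and $Z'_{m_1}=\emptyset$. Suppose $|\alpha_i\cdot\beta_i|>\kappa$ at $\gamma$, and take the least $m\ge i$ with $\gamma\in Z_m\cup Z_m'$. Then $|\alpha_m\cdot\beta_m|>\kappa/2$ at $\gamma$.

Since $E_m^S|\alpha_m\cdot\beta_m|^2\le Y_m$, the last inequality holds for at most a proportion $24y\kappa^{-2}$ of each $S$-segment of generation $m$ on which $Y_m\le6y$. The sets $Z'_m$ are handled by exchanging $S$ and $Q$. The total is
$$
 \lesssim M\bigl(y\kappa^{-4}+y^{-5}\eta^{1/k^2}\bigr)R^d,
$$
and we take $y=\eta^{1/(6k^2)}$.
\end{proof}

\section{Factoring the inner products}\label{sec:ridge}

Keep $t,m_1,R$, and let $f,g:\Gamma\to[-1,1]$ be supported in $B(R)$. We consider segments of generation at most $m_1$, and regard segments of the two kinds as different objects. For a segment $\sigma$ with $h(\sigma)=K$, let $u_\sigma\in L^2(K)$ be the restriction to $\sigma$ of $f$ (for an $S$-segment) or $g$ (for a $Q$-segment), transported by $h$.

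The \emph{hull} of a segment of generation $n$ is the union of the cells of $\cC_{n+t}$ that it meets. The \emph{class} $(K,H)$ consists of the segments of both kinds with image $K$ and hull $H$. We shall attach finitely many functions $v:K\to\R$ to classes $(K,H)$. Such a function is \emph{available} to $\sigma$ if $\sigma\subseteq H$ and $h(\sigma)\subseteq K$. Since the cells are nested, segments of one class have the same available functions. A function available to $\sigma$ is available to its subsegments.

Let $c$ be a vector with one coordinate for each attached function. Put $A_\sigma c=\sum c_vv|_{h(\sigma)}$, summed over the functions available to $\sigma$, and $T_\sigma=A_\sigma A_\sigma^*$. For dyadic $\lambda>0$ define
$$
 \phi_\lambda(\sigma)=\min_c\bigl(\|u_\sigma-A_\sigma c\|^2+\lambda|c|^2\bigr)\le\|u_\sigma\|^2\le1.
$$
The minimizer is $c=A_\sigma^*(T_\sigma+\lambda)^{-1}u_\sigma$. We put $a_\lambda(\sigma)=\sqrt\lambda\,c$ and $r_\lambda(\sigma)=u_\sigma-A_\sigma c$. Then $r_\lambda(\sigma)=\lambda(T_\sigma+\lambda)^{-1}u_\sigma$ and $\lambda c=A_\sigma^*r_\lambda(\sigma)$.

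\begin{lemma}\label{lem:dictionary}
Given a dyadic $\lambda_*\le1$, the functions can be attached so that
\begin{equation}\label{eq:residual}
 \sum_{\sigma\in(K,H)}|\sigma|\,\langle r_\lambda(\sigma),v\rangle_K^2\le\lambda^{1/2}2^{nd}
\end{equation}
for every class of generation $n$, every unit vector $v\in L^2(K)$ and every dyadic $\lambda\in[\lambda_*,1]$. Moreover, there is $W\ge0$ on $\Gamma$ with $\sum W\lesssim2^{td}R^d$ and $\tr T_\sigma\le\langle W\rangle_\sigma$ for all $\sigma$.
\end{lemma}
\begin{proof}
Treat the generations in decreasing order. As long as \eqref{eq:residual} fails for some class of the current generation and some $v,\lambda$, attach $\sqrt\lambda\,v$ to that class. Optimizing only the new coefficient lowers $\phi_\lambda(\sigma)$ by at least $\langle r_\lambda(\sigma),v\rangle^2/2$.

For each $\lambda$, the sum of $|\sigma|\phi_\lambda(\sigma)$ over the current generation starts at $O(R^d)$. It does not increase when a function is attached. Nor does it increase at the next generation, because children may use the coefficients of their parent. So the process terminates, and the sum of $2^{nd}$ over the functions attached for a given $\lambda$ is $O(\lambda^{-1/2}R^d)$.

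Let $W(\gamma)$ be the sum of $v(h(\gamma))^2$ over the functions $v$ attached to classes $(K,H)$ with $\gamma\in H$ and $h(\gamma)\in K$. The bound for the trace is immediate. The translates $S^j(H\cap h^{-1}(l))$, $0\le j<2^n$, are disjoint and lie in a ball of radius $O(2^{n+t})$. So $2^n|H\cap h^{-1}(l)|\lesssim2^{(n+t)d}$ for all $l$, and a function of squared norm $\lambda$ contributes $O(\lambda2^{(n+t)d})$ to $\sum W$. Summing gives $\sum W\lesssim2^{td}R^d\sum_{\lambda\le1}\lambda^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:ridge}
For this choice, $|a_\lambda(\sigma)|\le1$, $\sum_\lambda|a_\lambda(\sigma)|^2\le2$, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the $\sigma'$ are disjoint subsegments of $\sigma$, then
$$
 \sum_{\sigma'}|\sigma'|\bigl(\phi_\lambda(\sigma')+|a_\lambda(\sigma')-a_\lambda(\sigma)|^2\bigr)\le|\sigma|\phi_\lambda(\sigma).
$$
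\item If $\sigma,\sigma'$ are in the same class and $\Lambda\ge1$ is dyadic, then
$$
 \Bigl|\langle u_\sigma,u_{\sigma'}\rangle-\frac1{\sqrt2}\sum_{\lambda_*\le\lambda<\Lambda}a_\lambda(\sigma)\cdot a_{2\lambda}(\sigma')\Bigr|
 \le\lambda_*^{1/4}2^{m_1d/2}+\frac{\tr T_\sigma}\Lambda.
$$
\item For a class of generation $n$ and $\lambda_*\le\lambda\le1$,
$$
 \Bigl\|\sum_{\sigma\in(K,H)}|\sigma|\,a_\lambda(\sigma)\otimes a_\lambda(\sigma)\Bigr\|_\HS\lesssim\lambda^{1/4}2^{(n+t)d}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $T=T_\sigma$ and $R_\lambda=\lambda(T+\lambda)^{-1}$, so that
$$
 R_{2\lambda}-R_\lambda=\lambda T(T+\lambda)^{-1}(T+2\lambda)^{-1}.
$$
We have $|a_\lambda(\sigma)|^2=\langle\lambda T(T+\lambda)^{-2}u_\sigma,u_\sigma\rangle$. This operator is at most the identity and at most $2(R_{2\lambda}-R_\lambda)$, which gives the first two bounds.

For (a), evaluate the functional of $\sigma'$ at the minimizer for $\sigma$. By strong convexity the value is at least the expression in brackets. These values, weighted by $|\sigma'|$, sum to at most $|\sigma|\phi_\lambda(\sigma)$.

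In (b), the subtracted sum telescopes to $\langle u_\sigma,(R_\Lambda-R_{\lambda_*})u_{\sigma'}\rangle$. Now $\|I-R_\Lambda\|\le\tr T/\Lambda$, and \eqref{eq:residual} bounds the norm of $R_{\lambda_*}u_{\sigma'}=r_{\lambda_*}(\sigma')$.

For (c), note that $a_\lambda(\sigma)\cdot a_\lambda(\sigma')=\langle(I-R_\lambda)u_\sigma,r_\lambda(\sigma')\rangle$ within a class. By \eqref{eq:residual}, the square of the left side of (c) is at most $\lambda^{1/2}2^{nd}\sum_\sigma|\sigma|$, and $\sum_\sigma|\sigma|\le2|H|$.
\end{proof}

We record two consequences of (a). Let $\ba(\sigma)$ be the concatenation of $a_\lambda(\sigma)$ over some finite set of $\lambda$, and let $\phi$ be the corresponding sum of the $\phi_\lambda$. Define \emph{$\kappa$-stopping segments} recursively. Those of generation $m_1$ are stopping, and so are the maximal subsegments $\sigma'$ of a stopping segment $\sigma$ with $|\ba(\sigma')-\ba(\sigma)|>\kappa$. Telescoping (a) gives, for stopping $\sigma$,
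\begin{equation}\label{eq:stops}
 \sum_{\sigma'\subsetneq\sigma\text{ stopping}}|\sigma'|\le\kappa^{-2}|\sigma|\phi(\sigma).
\end{equation}
For $\sigma$ of generation $m\ge t$, let $\sigma[j]$, $0\le j<2^t$, be its subsegments of generation $m-t$ in increasing order, and put $\Delta(\sigma)^2=2^{-t}\sum_j|\ba(\sigma[j])-\ba(\sigma)|^2$. Put $\Delta=0$ on shorter segments. Telescoping (a) in each residue class of generations modulo $t$ gives
\begin{equation}\label{eq:square}
 \sum_{\sigma'\subseteq\sigma}|\sigma'|\Delta(\sigma')^2\le t|\sigma|\phi(\sigma).
\end{equation}

\section{Jump estimates and transference}\label{sec:jumps}

Put $b_N(\gamma)=N^{-1}\sum_{n=1}^Nf(S^n\gamma)g(Q^n\gamma)$. For $N\le2^{m_1-4}$ define $m=m(N)$ by $2^{m-5}<N\le2^{m-4}$. Call $N$ \emph{good} for $\gamma$ if $h(\gamma)+N\in K_m(h(\gamma))$ and $B(\gamma,2^m)$ lies in one cell of $\cC_m$.

\begin{proposition}\label{prop:finite}
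Let $C2^{-t}\le\delta\le1$, $L\ge1$, and let $p\ge1$ be an integer. For all but $O_p((2^{-t}+(t^2/L)^p)R^d)$ points $\gamma$, the sequence $b_N(\gamma)$ restricted to good $N$ has at most $L\delta^{-2}$ $\delta$-jumps.
\end{proposition}

\begin{proof}
Write $\varepsilon=2^{-t}$. Only $\gamma\in B(2R)$ matter. Since $|b_{N+1}-b_N|\le2/N$, the range $m(N)<t$ accounts for $O(t/\delta)$ jumps, and we ignore it. Choose $\Lambda=\varepsilon^{-d-3}$ and $\lambda_0=\varepsilon^{C_1}$, with $C_1$ a large integer. Choose $\lambda_*<\lambda_0$ so that $\lambda_*^{1/4}2^{m_1d/2}\le\varepsilon$.

\proofstep{1}{Factorization.}
Let $N$ be good for $\gamma$, and write $\sigma=\sigma_m^S(\gamma)$ and $\sigma'=\sigma_m^Q(\gamma)$. Let $w_j(N)$ be the proportion of $h(\gamma)+[1,N]$ lying in $h(\sigma[j])$. Then $\sum_jw_j=1$ and $w_j\le32\varepsilon$. At most two of these intervals are partly covered, so
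$$
 b_N(\gamma)=\sum_jw_j(N)\langle u_{\sigma[j]},u_{\sigma'[j]}\rangle+O(\varepsilon).
$$
By goodness, $\sigma[j]$ and $\sigma'[j]$ are in the same class, and Lemma~\ref{lem:ridge}(b) applies. We have $\tr T_{\sigma[j]}\le2^tE_m^SW(\gamma)$. By the maximal inequality this is at most $\varepsilon\Lambda$ for all $m,j$, outside $O(\varepsilon R^d)$ points $\gamma$.

\proofstep{2}{Small $\lambda$.}
Fix $j$ and $\lambda_*\le\lambda<\lambda_0$, and put
$$
 \alpha_m(\gamma)=a_\lambda(\sigma_m^S(\gamma)[j]),\qquad\beta_m(\gamma)=a_{2\lambda}(\sigma_m^Q(\gamma)[j]).
$$
These families are admissible with $\eta=C2^t\lambda^{1/4}$ and $M=Ct2^t$. Indeed, (i) is clear. As $\gamma$ runs through a ball of radius $2^m$, the segments $\sigma^S_m(\gamma)[j]$ fall into $O(1)$ classes, and each occurs at most $2^m$ times. So Lemma~\ref{lem:ridge}(c) gives (ii). For (iii), take $\ba=a_\lambda$. Put a segment of generation $m$ into $Z_m$ if it is $\kappa/4$-stopping, or if $2^{t/2}\Delta>\kappa/4$ for it or for its parent. Then \eqref{eq:stops} and \eqref{eq:square} bound $\sum|Z_m|$.

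Apply Proposition~\ref{prop:max} with $\kappa$ a small power of $\lambda$, and sum over $j$ and $\lambda$. The exceptional sets have total size $\lesssim2^{Ct}\lambda_0^cR^d$. Outside them, the terms with $\lambda<\lambda_0$ contribute $O(\lambda_0^c)$. For large $C_1$ these bounds are $O(\varepsilon R^d)$ and $O(\varepsilon)$.

\proofstep{3}{The remaining terms.}
Now let $\ba=(a_\lambda)_{\lambda_0\le\lambda<\Lambda}$ on $S$-segments and $\ba=(a_{2\lambda})_{\lambda_0\le\lambda<\Lambda}$ on $Q$-segments. Then $|\ba|\le\sqrt2$ and $\phi\lesssim t$. For nonexceptional $\gamma$ and good $N$ we have shown
$$
 b_N(\gamma)=2^{-1/2}\,\ba(\sigma)\cdot\ba(\sigma')+\sum_jw_j(N)\xi_{m,j}+O(\varepsilon),
$$
where $\xi_{m,j}=2^{-1/2}(\ba(\sigma[j])\cdot\ba(\sigma'[j])-\ba(\sigma)\cdot\ba(\sigma'))$. Note that $2^{-t}\sum_j|\xi_{m,j}|\le\Delta_m:=\Delta(\sigma)+\Delta(\sigma')$.

A $\delta$-jump of $b_N$ is a $\delta/4$-jump of one of the first two terms. Each such jump of the first term uses its own $\delta/20$-stopping segment through $\gamma$. On the range of $N$ with a given $m$, each $w_j$ has supremum and total variation $O(2^{-t})$, so those of the second term are $O(\Delta_m)$. Each of its jumps thus has an endpoint in a range with $\Delta_m\gtrsim\delta$, and such a range contains $O(\Delta_m^2/\delta^2)$ endpoints.

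So there are $O(\delta^{-2}Z(\gamma))$ jumps, where $Z(\gamma)=t+\delta^2n(\gamma)+\sum_m\Delta_m^2$ and $n(\gamma)$ counts the stopping segments through $\gamma$. By \eqref{eq:stops}, \eqref{eq:square} and Lemma~\ref{lem:carleson}, $\sum_{B(2R)}Z^p\lesssim_pt^{2p}R^d$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Suppose first that the group is nilpotent of step at most $s$, so that $\Gamma$ acts on $X$. Given $m_1\ge t$, take $R\ge2^{m_1}$ larger than the diameters of the cells of $\cC_{m_1}$. Let $E$ be the union of the $S$-segments of generation $m_1$ meeting $B(R)$, so $B(R)\subseteq E\subseteq B(2R)$. For each $N$, the first condition of goodness fails on at most $|E|/16$ points of $E$, because $h$ is equidistributed modulo $2^{m_1}$ on $E$. So does the second, by \eqref{eq:cells} and the choice of $\eta_0$.

Apply Proposition~\ref{prop:finite} to $f(\gamma)=F(\gamma x)$ and $g(\gamma)=G(\gamma x)$, cut off to $B(3R)$. Then apply Lemma~\ref{lem:transfer} and let $m_1\to\infty$. We obtain
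$$
 \mu\{J_\delta(B(F,G))>2L\delta^{-2}\}\lesssim_p2^{-t}+(t^2/L)^p\qquad(2^t\ge C/\delta).
$$
Taking $2^t$ comparable to $CL^p/\delta$ and integrating in $L$ gives the jump estimate for all exponents below $p$, and $p$ is arbitrary.

In general, $S^q$ and $Q^q$ generate a nilpotent group for some $q\ge1$. If $B'$ denotes the averages for this pair, then for $N\ge q$
\begin{equation}\label{eq:residues}
 B_N(F,G)=\frac1q\sum_{b=1}^qB'_{\lfloor N/q\rfloor}(F\circ S^{b-q},G\circ Q^{b-q})+O(q/N),
\end{equation}
and the jump estimate follows. Finally, $(V^\rho)^\rho\le\sum_{i\ge0}2^{(1-i)\rho}J_{2^{-i}}$, and this series converges in $L^p$ when $\rho>2$.
\end{proof}

\section{Three functions at finitely many scales}\label{sec:grid}

In this section $\bG=\Z/2^{n_1}\Z$, $m\ge2$, and $\cN$ is a nonempty set of at most $m$ generations $n\le n_1$. The \emph{chain} of $h\in\bG$ is the sequence $K_n(h)$, $n\in\cN$, in decreasing order.

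\begin{lemma}\label{lem:sparse}
Let $\Omega$ be a finite probability space, and let $u$ and $v_{h,\omega}$, for $(h,\omega)\in\bG\times\Omega$, be functions $\bG\to[-1,1]$. Let $0<\kappa,\eta\le1/2$ and $L=\lceil C\kappa^{-2}\log(1/\eta)\rceil$. A random procedure assigns a function $u_K$ to each interval $K$ with generation in $\cN$, as follows.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along each chain, $u_K$ evolves from $0$ through at most $L$ operations. Each either resets it to $0$ or adds some $\pm\kappa v_{h',\omega'}$.
\item Given the earlier operations, a pair $(h',\omega')$ chosen at $K$ has density at most $1/\eta$ with respect to the product probability on $K\times\Omega$.
\item For an independent random $(h,\omega)\in\bG\times\Omega$, with probability at least $1-2m\eta$ we have $|\langle u-u_K,v_{h,\omega}\rangle_K|\le\kappa$ for all $K$ in the chain of $h$.
\end{enumerate}
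\end{lemma}
\begin{proof}
At $K$, inherit the function from the preceding interval of the chain, and reset it if $\|u-u_K\|_{L^2(K)}^2>2$. As long as the pairs in $K\times\Omega$ violating the inequality in (c) have probability greater than $\eta$, sample one of them and add $\pm\kappa v_{h',\omega'}$, with the sign of the inner product.

Every operation lowers $\|u-u_K\|^2_{L^2(K)}$ by at least $\kappa^2$, and this quantity is at most $2$ after the possible reset. So the numbers of operations satisfy the hypothesis of Lemma~\ref{lem:carleson} with $M=O(\kappa^{-2})$. At most a proportion $\eta$ of the chains need more than $L$ operations; halt those after $L$. For the other chains, each generation violates (c) with probability at most $\eta$.
\end{proof}

Let $f_1(y,z)$, $f_2(x,z)$ and $f_3(x,y)$ be functions $\bG\to[-1,1]$ depending on the indicated parameters in $\bG$. Fix offsets $\alpha_j\in\bG$ for $1\le j\le r$ and $\beta_l\in\bG$ for $1\le l\le r^2$. Put $h=x+y+z$, $y_j=y+\alpha_j$, $z_l=z+\beta_l$ and
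$$
 X_n^{jl}=\bigl\langle f_1(y_j,z_l)f_2(x,z_l)f_3(x,y_j)\bigr\rangle_{K_n(h)}.
$$

\begin{proposition}\label{prop:grid}
Let $0<\delta,\theta\le1/2$, $s\ge1$, and $r\ge(s\log(mr)/(\delta\theta))^C$. For uniform $(x,y,z)\in\bG^3$, the probability that both of the following hold is at most $(mr)^{-4}$.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item For every $n\in\cN$, at most $s$ pairs $(j,l)$ have $|X_n^{jl}|>\delta$.
\item At least $\theta r^3$ pairs $(j,l)$ have $\max_{n\in\cN}|X_n^{jl}|>8\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:sparse} in three rounds, with independent randomness in every run. In round $i$ take $\eta_i=(mr)^{-10^i}$. Take $\kappa_1=\delta$, $\kappa_2=\delta/L_1$ and $\kappa_3=\delta/(L_1L_2)$, where $L_i$ is the bound of the lemma. Then $L=L_1L_2L_3\le(\delta^{-1}\log(mr))^{O(1)}\le r$.

Let $\nu_0$ be the law of a uniform integer in $(-2^n,2^n)$, with $n$ uniform in $\cN$. If $h'$ is uniform in $K_n(h)$, the law of $h'-h$ is at most $2m\nu_0$. Let $\nu$ be the convolution of $\nu_0$ with the uniform law on the list of all offsets.

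\proofstep{1}{Remove the dependence on $x$.}
In round one, for each $(x,z,l)$, identify $h$ with $y$ and take
$$
 u=f_2(x,z_l),\qquad v_{h,j}=f_1(y_j,z_l)f_3(x,y_j),
$$
with $j$ uniform. Except with probability $2mr^3\eta_1$, conclusion (c) holds for all $j,l$. Then $X_n^{jl}$ is within $\delta$ of a combination of at most $L_1$ terms
$$
 \bigl\langle f_3(x,y+b)\cdot f_3(x,y_j)f_1(y+b,z_l)f_1(y_j,z_l)\bigr\rangle_{K_n(h)},
$$
with coefficients of modulus at most one. The selected values $b$ do not depend on $j$. Given $(x,y,z)$, each has conditional law at most $C(mr)^{12}\nu$.

In round two, for each $(x,y,b)$, identify $h$ with $z$ and take
$$
 u=f_3(x,y+b),\qquad v_{h,(j,l)}=f_3(x,y_j)f_1(y+b,z_l)f_1(y_j,z_l),
$$
with $(j,l)$ uniform. For fixed $b$, conclusion (c) fails for some $(j,l)$ with probability at most $2mr^3\eta_2$. So it fails for one of the at most $r^2L_1$ selected values $b$ with probability $O((mr)^{20}\eta_2)$. Otherwise each term above is within $\kappa_2$ of a combination of at most $L_2$ terms
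$$
 \bigl\langle f_3(x,y_j)f_3(x,y_{j'})\cdot w^{jj'}_{l,b,c}\bigr\rangle_{K_n(h)},
$$
where
$$
 w^{jj'}_{l,b,c}=f_1(y+b,z_l)f_1(y_j,z_l)f_1(y+b,z+c)f_1(y_{j'},z+c).
$$
Each selected $c$ has conditional law at most $C(mr)^{102}\nu$.

In round three, for each $(x,y,j,j')$, identify $h$ with $z$ and take
$$
 u=f_3(x,y_j)f_3(x,y_{j'}),\qquad v_{h,(l,b,c)}=w^{jj'}_{l,b,c},
$$
with $l$ uniform and $b,c$ independent of law $\nu$. By the bounds on the laws of the selected $b$ and $c$, conclusion (c) fails for a term that we need with probability $O((mr)^{130}\eta_3)$. The functions $w^{jj'}_{l,b,c}$ do not involve $x$.

Thus, except with probability $(mr)^{-5}$, we have $|X_n^{jl}-Y_n^{jl}|\le3\delta$ for all $n,j,l$. Here $Y_n^{jl}=\langle\Phi_n^{jl}\rangle_{K_n(h)}$, and $\Phi_n^{jl}$ is a combination of products of eight functions $f_1(\cdot,\cdot)$, with $|\Phi_n^{jl}|\le L$.

\proofstep{2}{Count transcripts.}
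The \emph{transcript} lists the operations along the chain of $h$ in the runs that we used. For each it records the run, the generation, the kind (reset, $+$ or $-$), and for an addition the pair $(h'-h,\omega')$. A run of round two is named by the first operation that selected its $b$. There are $r^2$ runs in each of rounds one and three, and at most $r^2L_1$ in round two. So there are at most $B=3r^2L$ operations.

The transcript and $(y,z)$ determine all the functions $\Phi_n^{jl}$, and these change only at the at most $B$ generations where an operation occurs. By Lemma~\ref{lem:sparse}(b), the probability of a transcript $\tau$ given $(x,y,z)$ is at most a number $q(\tau)$ independent of $(x,y,z)$. Namely, $q(\tau)$ is the product over the additions of $2m\eta_3^{-1}\nu_0(h'-h)\mathbb P(\omega')$. Consequently $\sum_\tau q(\tau)\le(mr)^{O(B)}$.

\proofstep{3}{A fixed transcript.}
Fix $\tau,y,z$, and let $x$, hence $h$, be uniform. As $n$ decreases through $\cN$, each $Y^{jl}_n$ is a martingale between changes. Let $\mathcal E$ be the event that at most $s$ pairs have $|Y_n^{jl}|>4\delta$ at each $n$, and that at least $\theta r^3$ pairs have $|Y_n^{jl}|>5\delta$ at some $n$.

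Open the pair $(j,l)$ at the first generation $n_0$ with $|Y^{jl}_{n_0}|>5\delta$, and let $\epsilon$ be the sign of this value. Close it when $\epsilon Y_n^{jl}\le4\delta$, or on reaching the last generation before a change, or the last generation of $\cN$. Let $\psi^{jl}$ be zero before opening, $\epsilon(Y_{n_0}^{jl}-Y_n^{jl})$ while the pair is open, and constant after closing. Freeze all these processes if more than $s$ pairs are open at once. Each $\psi^{jl}$ is a martingale bounded by $2L$, and at most $s$ of them move at each step. By the inequality of arithmetic and geometric means,
$$
 \prod_{j,l}\bigl(1+\psi^{jl}/4L\bigr)^{1/s}
$$
is a supermartingale starting at $1$.

On $\mathcal E$ nothing is frozen, and all but $s(B+1)$ of the opened pairs end with $\psi^{jl}\ge\delta$. Markov's inequality gives
$$
 \mathbb P(\mathcal E)\le\exp\Bigl(B+1-\frac{\theta\delta r^3}{8sL}\Bigr).
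$$
Outside the exceptional event of Step~1, (A) and (B) imply $\mathcal E$ for the transcript that occurs. Since $B=3r^2L$, the hypothesis on $r$ gives $\sum_\tau q(\tau)\mathbb P(\mathcal E)\le(mr)^{-5}$.
\end{proof}

\section{Averages of structured functions}\label{sec:structured}

Fix distinct nonzero integers $a_1,a_2,a_3$. For functions $g_j$ on $\Z$ put
$$
 \sA_n(g_1,g_2,g_3)(x)=2^{-n}\sum_{k=1}^{2^n}\prod_{j=1}^3g_j(x+a_jk).
$$
For an interval $K$, let $\|\varphi\|_{\cA(K)}$ be the least $D$ such that $\varphi(w_1+w_2+w_3)$ is $D$ times a convex combination of products $b_1(w_2,w_3)b_2(w_1,w_3)b_3(w_1,w_2)$ with $|b_i|\le1$, on the set where $w_1+w_2+w_3\in K$ and $0\le w_2,w_3<|K|$. This norm is submultiplicative and does not increase when $K$ shrinks. Splitting according to the value of $w_1$ gives
\begin{equation}\label{eq:trivial}
 \|\varphi\|_{\cA(K)}\le3|K|\sup_K|\varphi|.
\end{equation}
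Let $M$ be a prime between $10|K|$ and $20|K|$. If $\psi$ is supported on $K$, then averaging over $w_2,w_3$ and applying Cauchy--Schwarz three times gives
\begin{equation}\label{eq:dual}
 |\langle\psi,\varphi\rangle_K|\lesssim\|\varphi\|_{\cA(K)}\|\psi\|_{U^3(\Z/M\Z)},
\end{equation}
where $U^3$ is the Gowers norm.

We use the inverse theorem of Green and Tao \cite[Theorem~10.9]{GTU3} with the bounds supplied by Sanders \cite{Sanders}; see \cite[Appendix~A]{Leng} for this form. Braces denote coordinatewise fractional parts.

\begin{theorem}\label{thm:inverse}
Let $M$ be prime, $|\psi|\le1$ and $\|\psi\|_{U^3(\Z/M\Z)}\ge\eta$, where $0<\eta\le1/10$. There are $r\le\log^C(1/\eta)$, $\theta\in(M^{-1}\Z)^r$ and a real polynomial $q$ on $\R^r$ of degree at most two with
$$
 \bigl|\E_{x\in\Z/M\Z}\,\psi(x)e(-q(\{\theta x\}))\bigr|\ge\exp(-\log^C(1/\eta)).
$$
\end{theorem}

A sequence $(X_n)$ of functions on $K$ is \emph{$(m,\varepsilon)$-tame} if its indices split into at most $m$ intervals such that, for all but $\varepsilon|K|$ points $x$, the sequence $X_n(x)$ oscillates by at most $\varepsilon$ on each of them. The intervals do not depend on $x$.

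\begin{proposition}\label{prop:tame}
Let $g_1,g_2,g_3$ be supported on an interval $K$, with $|g_j|\le1$ and $\|g_j\|_{\cA(K)}\le D$, where $D\ge3$. For $0<\varepsilon\le1/3$, the sequence $\sA_n(g_1,g_2,g_3)$ is $(m,\varepsilon)$-tame on $K$, with $\log m\le\log^C(D/\varepsilon)$.
\end{proposition}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $\exp(\log^{O(1)}(D/\varepsilon))$. We write $\Delta$ for moderate quantities, and may replace $\varepsilon$ by $\varepsilon/\Delta$ a bounded number of times. A sum of $\Delta$ sequences, each $(m,\varepsilon/\Delta)$-tame and multiplied by a function of $x$ bounded by one, is $(m\Delta,\varepsilon)$-tame.

The averages with $2^n\ge|K|/\varepsilon$ are at most $\varepsilon$. We may make the $O(\log(1/\varepsilon))$ preceding generations singletons, and discard the points near the ends of $K$. So we may assume that $2^n\le|K|$ and that all points $x+a_jk$ lie in $K$.

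Let $w(v)=\prod_{i\le r}\max(1-|v_i|,0)$ on $\R^r$; its integer translates sum to one. An \emph{atom} is a function
$$
 \chi(x)=\sum_{v\in\theta x+\Z^r}w(v)e(q(v)),
$$
with $\theta\in\R^r$, $q$ real of degree at most two, and $r\le\log^{O(1)}(D/\varepsilon)$. We use the following consequence of Fej\'er summation. A function on $[-1,1]^r$ with moderate supremum and Lipschitz constant is uniformly within $\varepsilon$ of a combination of a fixed, moderate number of characters $e(l\cdot v/4)$, with coefficients bounded by that supremum.

\proofstep{1}{Reduction to atoms.}
In Theorem~\ref{thm:inverse}, with $1/\eta$ moderate, we may replace $e(q(\{\theta x\}))$ by an atom, at a moderate cost. If $M$ is moderate, a character will do. Otherwise, each nonzero coordinate of $\theta x$ is equidistributed on $M^{-1}\Z/\Z$. So we may insert a Lipschitz cutoff in $\{\theta x\}$ that vanishes near the boundary of the cube. Divide the cutoff by $w$, expand the quotient in characters, and pigeonhole.

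It follows that $g_j$ is within $\varepsilon$, in normalized $L^1(K)$, of a combination of atoms with moderate coefficient sum $\Delta$. Otherwise Hahn--Banach gives $\psi$ on $K$ with $|\psi|\le1$, $|\langle\psi,g_j\rangle_K|\ge\varepsilon$ and $|\langle\psi,\chi\rangle_K|\le1/\Delta$ for all atoms. For large $\Delta$ this contradicts \eqref{eq:dual} and the inverse theorem. By random sampling, a moderate number of atoms suffices.

Approximate $g_1,g_2,g_3$ in turn, each with error $\varepsilon^2$ divided by the earlier coefficient sums. By the maximal inequality this changes all the averages by $O(\varepsilon)$, outside $O(\varepsilon|K|)$ points. It remains to prove tameness for three atoms.

\proofstep{2}{Separation of variables.}
For up to three atoms $\chi_j$, we claim that uniformly in $x,k\in\Z$,
\begin{equation}\label{eq:separate}
 \prod_j\chi_j(x+a_jk)=e(\omega(x)k)\sum_{i\le\Delta}c_i(x)\chi_i'(k)+O(\varepsilon).
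\end{equation}
Here $|c_i|\le1$, the $\chi_i'$ are atoms, and $\omega:\Z\to\T$ is such that
\begin{equation}\label{eq:freiman}
 \omega(x_1)+\omega(x_2)-\omega(x_3)-\omega(x_1+x_2-x_3)
\end{equation}
always lies in a fixed set $\mathcal F$ of moderate size.

By adding dummy variables, we may assume that the atoms share $\theta$. With $u=\{\theta x\}$, the left side of \eqref{eq:separate} equals
$$
 \sum_{v\in\theta k+\Z^r}w(v)\prod_j\sum_{l_j\in\Z^r}w(u+a_jv+l_j)e(q_j(u+a_jv+l_j)).
$$
At most $C^r$ tuples $(l_j)$ occur. For each, the total phase is $q'(u)+q''(v)+Pu\cdot v$, with a matrix $P$ independent of the tuple. Put $\omega(x)=\lfloor Pu\rfloor\cdot\theta$, so that $e(\lfloor Pu\rfloor\cdot v)=e(\omega(x)k)$. The factor
$$
 e\bigl(q'(u)+(Pu-\lfloor Pu\rfloor)\cdot v\bigr)\prod_jw(u+a_jv+l_j)
$$
is Lipschitz in $v$, uniformly in $x$. Expanding it in characters gives \eqref{eq:separate}. In \eqref{eq:freiman}, the corresponding combination of the vectors $u$ is an integer vector with bounded coordinates. So the combination of the vectors $\lfloor Pu\rfloor$ takes at most $C^r$ values.

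It remains to prove tameness of $X_n(x)=2^{-n}\sum_{k=1}^{2^n}\chi(k)e(\omega(x)k)$ for one atom $\chi$.

\proofstep{3}{Linearization of $\chi$.}
Let $N\le|K|$ be the largest power of two for which $|\langle\chi(k)e(\beta k)\rangle_{[1,N]}|>\varepsilon$ for some $\beta$. Then $|X_n|\le\varepsilon$ when $2^n>N$. If there is no such $N$, or if $N\le16/\varepsilon$, we are done. Put $H=\lfloor\varepsilon N/8\rfloor$. For $1\le y\le H$ we have $|\langle\chi(y+k)e(\beta k)\rangle_{[1,N]}|\ge3\varepsilon/4$.

Expand $\chi(y+k)$ by \eqref{eq:separate}, with error $\varepsilon/4$ and frequency map $\omega'$. For each $y$, some $\chi_i'$ has mean at least $1/\Delta$ on $[1,N]$ against $e((\omega'(y)+\beta)k)$. By the large sieve inequality, the frequencies $\omega'(y)$, $1\le y\le H$, therefore lie in moderately many arcs of length $1/N$. Rounding them to accuracy $\varepsilon/(\Delta N)$, we get
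$$
 \chi(y+k)=\sum_{i\le\Delta}p_i(y)p_i'(k)+O(\varepsilon)\qquad(1\le y\le H,\ |k|\le N),
$$
with $|p_i|,|p_i'|\le1$ supported on these ranges. Average over $y$ with $y+k$ fixed. On $[1,N]$ this gives $\chi=H^{-1}\sum_ip_i*p_i'+O(\varepsilon)$. By Plancherel, $\chi(k)=\int_\T e(\xi k)\,d\nu(\xi)+O(\varepsilon)$ there, with $\nu$ absolutely continuous and of moderate total variation.

Thus $X_n(x)=\int D_n(\omega(x)+\xi)\,d\nu(\xi)+O(\varepsilon)$ for $2^n\le N$, where $D_n(\beta)=2^{-n}\sum_{k=1}^{2^n}e(\beta k)$. For any $\varepsilon'>0$, the kernel $D_n$ is within $\varepsilon'$ of a function of total variation $O(1/\varepsilon')$. So we may cut $\T$ into moderately many arcs of small $|\nu|$-mass and move the mass of each to a point. It remains to prove tameness of $D_n(\omega(x)+\xi)$ for fixed $\xi$.

\proofstep{4}{Few sizes of frequencies.}
Put $\varrho(x)=\|\omega(x)+\xi\|_\T$. Let $Z$ consist of $\lceil\varepsilon|K|\rceil$ points of $K$ with the smallest values of $\varrho$, and fix $z_0\in Z$. If $\varrho(x)>4\max_Z\varrho$, then for each $z\in Z$ there is $f\in\mathcal F$ with
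$$
 \varrho(x)/2\le\|\omega(x+z-z_0)+f+\xi\|_\T\le2\varrho(x).
$$
So $x$ accounts for $|Z|$ of the at most $3|K||\mathcal F|$ pairs $(x+z-z_0,f)$. Values of $\varrho$ whose ratio exceeds four account for disjoint sets of pairs. Hence, outside at most $\varepsilon|K|$ points, $\varrho$ is zero or lies in $O(|\mathcal F|/\varepsilon)$ dyadic ranges. Finally, $D_n(\omega(x)+\xi)$ is $1+O(\varepsilon)$ if $2^n\varrho(x)\le\varepsilon$, and $O(\varepsilon)$ if $2^n\varrho(x)\ge1/\varepsilon$. This proves tameness.
\end{proof}

\section{Triple averages of bounded functions}\label{sec:triple}

Put $a=\max|a_j|$, and fix $t$ with $2^t\ge16a$. Call $x$ \emph{central} at generation $n$ if the binary digits of $x$ in positions $n,\dots,n+t-1$ form a number in $[a,2^t-a)$. This holds for at least $7/8$ of all $x$, and it implies that $x+a_jk\in K_{n+t}(x)$ for $|k|\le2^n$. For an interval $W\subseteq[-2^n,2^n]$ of $2^n$ integers, define $\sA_W$ like $\sA_n$, with $k\in W$.

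\begin{lemma}\label{lem:test}
Let $|g_j|\le1$ and $1\le H\le2^n$, and let the nonempty set $E$ be covered by $\nu$ intervals of length $H$. There is $\varphi$ with $|\varphi|\le1$, supported on points $x+a_1k$ with $x\in E$ and $k$ within $O(H)$ of $W$, such that
$$
 \langle|\sA_W(g_1,g_2,g_3)|\rangle_E\le2^{-n}\sum_wg_1(w)\varphi(w)+O(H2^{-n})
$$
and $\|\varphi\|_{\cA(K)}\lesssim\nu|K|/|E|$ whenever $|K|\ge H$. It does not depend on $g_1$ except through the signs of $\sA_W$ on $E$.
\end{lemma}
\begin{proof}
Split $E$ into $\nu$ pieces of diameter less than $H$. For $x$ in a piece containing $x_0$, replace the condition $k\in W$ by the condition that $x+a_2k$ lie in the convex hull of $x_0+a_2W$. This changes $O(H)$ values of $k$. Let $\varphi(w)$ be $|E|^{-1}$ times the sum of $\operatorname{sgn}\sA_W(x)\,g_2(x+a_2k)g_3(x+a_3k)$ over these pairs $(x,k)$ with $x+a_1k=w$.

Only the norm bound needs proof. Each piece contributes $|E|^{-1}\sum_k\prod_{i=1}^3G_i(w+c_ik)$, where the $c_i$ are fixed nonzero integers, $|G_i|\le1$, and $G_1$ is supported on an interval of length $H$. Put $w=w_1+w_2+w_3$ and $k=k'-\sum_i\lfloor w_i/c_i\rfloor$. The $i$-th factor then depends on $w_i$ only through its residue modulo $c_i$, and only $O(|K|)$ values of $k'$ contribute. Splitting into residue classes gives the bound.
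\end{proof}

\begin{proposition}\label{prop:block}
Let $K_0$ be a dyadic interval, and $\cT$ a family of dyadic subintervals that contains, with each member, its ancestors in $K_0$. Let $g_j$ be supported on $K_0$, with $|g_j|\le1$ and $\|g_j\|_{\cA(K_0)}\le D$, where $D\ge3$. Let $0<\delta\le c$ and $R\ge(\delta^{-1}\log D)^C$. Assume that
\begin{equation}\label{eq:rare}
 |\langle g_1,\varphi\rangle_K|\le\delta\quad\text{whenever }K\in\cT,\ |\varphi|\le1,\ \|\varphi\|_{\cA(K)}\le R.
\end{equation}
Then, for all but $\delta^4|K_0|$ points $x\in K_0$, we have $|\sA_n(g_1,g_2,g_3)(x)|\le C\delta$ whenever $x$ is central at $n$ and $K_{n+t}(x)\in\cT$.
\end{proposition}

\begin{proof}
Call $(x,n)$ \emph{relevant} if $x$ is central at $n$ and $K_{n+t}(x)\in\cT$. Let $u$ be the least integer with $2^{-u}\le\delta$. If $n<u$, then \eqref{eq:trivial} allows $\varphi=\operatorname{sgn}g_1$ in \eqref{eq:rare}, and the conclusion follows. So assume $n\ge u$.

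\proofstep{1}{Finitely many generations.}
Apply Proposition~\ref{prop:tame} with $\varepsilon=\delta^5$, obtaining $m_0$ intervals of generations. Restrict them to $n\ge u$ with $2^{n+t}\le|K_0|$. Let $\cN$ consist of the largest $\lceil C\log(m_0/\delta)\rceil$ generations of each interval, or all of them if there are fewer. Centrality at generations spaced $t$ apart is independent. So outside $2\delta^5|K_0|$ points, each relevant $(x,n)$ has a relevant $(x,n')$ with $n'\in\cN$, $n'\ge n$ and $|\sA_n(x)-\sA_{n'}(x)|\le\delta$. It suffices to treat $n\in\cN$. Put $m=|\cN|+2$, so $\log m\le\log^C(D/\delta)$.

\proofstep{2}{Ranges of generations.}
Bisect $\cN$ repeatedly into sets of consecutive elements, called \emph{ranges}, down to singletons. Let $n_*(x)$ be the largest $n$ with $K_n(x)\subseteq K_0$ and $K_n(x)\notin\cT$, or $-\infty$ if there is none. For a range $J$ with extreme elements $n_-\le n_+$, put
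$$
 H=2^{n_--u},\qquad Z_J=\{x\in K_0:n_--u\le n_*(x)<n_++t\},\qquad g_J=g_1\one_{n_*<n_++t}.
$$
Then $\sum_J|Z_J|\lesssim u|K_0|\log m$. For relevant $(x,n)$ with $n\in J$, replacing $g_1$ by $g_J$ does not change $\sA_n(x)$.

Say that $J$ \emph{fails} at $(x,n)$, where $n\in J$, if $|Z_J\cap3K_{n+t}(x)|>\delta2^{n+t}$. For a dyadic interval $P\subseteq K_0$ of length $H$, this is independent of $x\in P$. Let $I(P)$ be the set of $n\in J$ such that $J$ fails on $P$ at no generation $n'\ge n$ of $J$. We claim that for $n\in I(P)$ and every $W$ of length $2^n$ as above,
\begin{equation}\label{eq:density}
 \bigl|\{x:\operatorname{dist}(x,P)\le4aH,\ |\sA_W(g_J,g_2,g_3)(x)|>C_1\delta\}\bigr|\lesssim H/R.
\end{equation}
Otherwise, apply Lemma~\ref{lem:test} to this set. We get $\varphi$ supported in $3K_{n+t}(x)$, for $x\in P$, with norm at most $R$ on each interval of length $H$. A dyadic interval of that length belongs to $\cT$, or lies in $Z_J$, or is one on which $g_J$ vanishes. So \eqref{eq:rare} gives $\sum g_J\varphi\lesssim\delta2^n$, a contradiction for large $C_1$.

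In the same way, for $K\in\cT$ of generation $n+t$, Lemma~\ref{lem:test} with intervals of length $2^{n-u}$ gives
\begin{equation}\label{eq:single}
 |\{x\in K\text{ central at }n:\ |\sA_n(x)|>C_1\delta\}|\lesssim|K|/(\delta R).
\end{equation}

\proofstep{3}{Heavy intervals.}
Put $\theta=\delta^7/\log m$. Call $x\in P$ a \emph{peak} if $|\sA_n(g_J,g_2,g_3)(x)|>C_2\delta$ for some $n\in I(P)$, where $C_2$ is large compared with $C_1$. Call $P$ \emph{heavy} if it contains at least $\theta H$ peaks. We show that the heavy intervals, over all ranges $J$, have total length at most $\delta^5|K_0|$.

Fix $J$ and a value $I$ of $I(P)$; there are $O(m^2)$ choices. Put $r=\lceil(\delta^{-1}\log m)^{C_3}\rceil$ with $C_3$ large, and $s=\lceil\log(mr)\rceil^2$. Embed $K_0$ in a group $\bG$ of size $2^{O(1)}|K_0|$, large enough to avoid wraparound. Choose $\pi_0,x,y,z$ uniformly in $\bG$ and the offsets $\alpha_j,\beta_l$ uniformly in $[0,H)$, all independently. Put $\pi=\pi_0+a_1x+a_2y+a_3z$, which is independent of $h=x+y+z$. Define
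$$
 f_1(y,z)(k)=g_J(\pi+a_1(k-h)),
$$
and define $f_2(x,z)$ and $f_3(x,y)$ likewise from $g_2,a_2$ and $g_3,a_3$. The omitted variable cancels in each case. In the notation of Section~\ref{sec:grid},
$$
 X_n^{jl}=\sA_W(g_J,g_2,g_3)(\pi_{jl})+O(\delta),\qquad W=K_n(h)-h,\quad\pi_{jl}=\pi+a_2\alpha_j+a_3\beta_l.
$$

Let $P$ be heavy with $I(P)=I$, and condition on $\operatorname{dist}(\pi,P)\le2aH$. We examine (A) and (B) of Proposition~\ref{prop:grid} for the generations in $I$, with $2C_1\delta$ in place of $\delta$.

If (A) fails at $n$, then $\lceil\sqrt s\,\rceil$ of the offending pairs lie in distinct rows, or in distinct columns. Given $\pi$, $h$ and the column offsets, pairs in distinct rows offend independently, each with probability $O(1/R)$ by \eqref{eq:density}. The same holds for columns. So (A) fails with probability at most $2m(Cr^3/R)^{\sqrt s}\le2/r$.

Each $\pi_{jl}$ is a peak of $P$ with probability $\gtrsim\theta$. Given this, $h\bmod2^n\le\delta2^n$ at the generation $n$ of the peak with probability at least $\delta$. In that case $W$ differs from $[1,2^n]$ in $O(\delta2^n)$ elements, and $|X_n^{jl}|>16C_1\delta$. The expected number of such pairs is $\gtrsim\theta\delta r^3$. So (B) holds, with $c\theta\delta$ in place of $\theta$, with probability $\gtrsim\theta\delta$.

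The neighborhoods of the intervals $P$ have bounded overlap. Proposition~\ref{prop:grid}, applied for each $\pi_0$ and each choice of offsets, thus gives $\theta\delta\sum|P|\lesssim(mr)^{-4}|K_0|$. Summing over $J$ and $I$ proves the claim.

\proofstep{4}{Conclusion.}
Let $(x,n)$ be relevant, with $n\in\cN$ and $|\sA_n(x)|>C_2\delta$. Suppose first that the range $\{n\}$ fails at $(x,n)$. The intervals $K_{n+t}(x)$ where this happens have total length $\lesssim\delta^{-1}\sum_J|Z_J|$, and \eqref{eq:single} shows that fewer than $\delta^5|K_0|$ points $x$ arise.

Otherwise, take the largest range $J\ni n$ that fails at $x$ at no generation $n'\ge n$. Then $x$ is a peak of the corresponding interval $P$. Either $J=\cN$, or the parent $J'$ of $J$ fails at some $(x,n')$ with $n'\ge n$, and hence on all of $P$. By the maximal inequality, $J'$ fails at $O(|Z_{J'}|/\delta)$ points. So the peaks arising in intervals that are not heavy number
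$$
 \lesssim\theta\Bigl(|K_0|+\delta^{-1}\sum_J|Z_J|\Bigr)\lesssim\delta^5|K_0|.
$$
Together with Step~3, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple} for bounded functions]
By merging equal speeds and inserting constant functions, we may assume that the $a_j$ are distinct and nonzero. Put $\delta_i=i^{-2}$ and $R_i=\exp(2^i)$ for $i\ge i_0$, with $i_0$ large. Let $K_*$ be a dyadic interval and $f_1,f_2,f_3:K_*\to[-1,1]$.

\proofstep{1}{Structured approximations.}
Choose a polynomial $p_i:[-2,2]\to[-1,1]$ within $\delta_i^2/20$ of the function $\max(-1,\min(1,\cdot))$, with degree and logarithm of coefficient sum at most $\delta_i^{-C}$. We define $s_{ij}^K:K\to[-1,1]$ on the dyadic intervals $K\subseteq K_*$, from the top down. Start with the restriction of the function of the parent, or with $0$ at $K_*$. While some $\varphi$ with $|\varphi|\le1$ and $\|\varphi\|_{\cA(K)}\le R_i$ has $\langle f_j-s_{ij}^K,\varphi\rangle_K>\delta_i$, replace $s_{ij}^K$ by $p_i(s_{ij}^K+\delta_i\varphi)$.

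Each update lowers $\|f_j-s_{ij}^K\|^2_{L^2(K)}$ by at least $\delta_i^2/2$. So the sum of $|K|$ over the updates at level $i$ is $O(\delta_i^{-2}|K_*|)$. Discard the points whose intervals undergo more than $\delta_i^{-3}$ updates in total at some level $i$; there are $O(|K_*|/i_0)$ of them. On each interval containing a remaining point, submultiplicativity gives
$$
 \|s_{ij}^K\|_{\cA(K)}\le D_i,\qquad\log D_i=2^i\exp(\delta_i^{-4}).
$$
For large $i_0$, we have $R_i\ge(\delta_i^{-1}\log D_{i+1})^C$.

\proofstep{2}{Telescoping.}
Let $x$ be central at $n$, with $K=K_{n+t}(x)\subseteq K_*$, and write $s_i^K=(s_{ij}^K)_j$. By \eqref{eq:trivial}, $\langle|f_j-s_{ij}^K|\rangle_K\le\delta_i$ for large $i$. Hence
$$
 \sA_n(f_1,f_2,f_3)(x)=\sA_n(s_{i_0}^K)(x)+\sum_{i\ge i_0}\bigl(\sA_n(s_{i+1}^K)-\sA_n(s_i^K)\bigr)(x).
$$
The $i$-th summand is a sum of three averages, each with one input $s_{i+1,j}^K-s_{ij}^K$. Half of this input satisfies \eqref{eq:rare} on $K$, with $\delta_i$ and $R_i$.

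Let $K_0$ be $K_*$ or an interval with an update at level $i$ or $i+1$, and suppose that it contains a remaining point. Let $\cT$ consist of the subintervals reached from $K_0$ with no further such update. The inputs are fixed on $\cT$, and Proposition~\ref{prop:block} applies after relabelling. The intervals $K_0$ have total length $O(\delta_i^{-2}|K_*|)$. So outside $O(\delta_i^2|K_*|)$ further points, the $i$-th summand is $O(\delta_i)$ at all central generations.

To the first term, apply Proposition~\ref{prop:tame} with $\varepsilon=\delta_{i_0}^4$, on $K_*$ and on each interval with an update at level $i_0$. A remaining point lies in at most $\delta_{i_0}^{-3}+1$ of these. Altogether, outside $O(|K_*|/i_0)$ points, $\sA_n(f_1,f_2,f_3)(x)$ restricted to central generations has at most $n(i_0)$ jumps of size $C/i_0$. The number $n(i_0)$ does not depend on $K_*$ or on the $f_j$.

\proofstep{3}{Transference.}
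Normalize $|F_j|\le1$, and let $A_N$ be the averages in the theorem. Take $f_j(x)=F_j(T^x\omega)$ for $\omega\in X$, apply Lemma~\ref{lem:transfer}, and let $|K_*|\to\infty$. Outside a set of measure $O(1/i_0)$, the sequence $(A_{2^n})$ has finitely many $C/i_0$-jumps. As $i_0$ is arbitrary, it converges almost everywhere.

Splitting into residue classes as in \eqref{eq:residues}, and using the speeds $qa_j$, we see that $(A_{q2^n})_n$ converges almost everywhere for each $q\ge1$. All these limits equal the $L^2$ limit of $A_N$, which exists by \cite{HK,Walsh}. Every $N\ge q_0$ is within a factor $1+1/q_0$ of some $q2^n$ with $q_0\le q\le2q_0$. So $A_N$ is eventually within $O(1/q_0)$ of that limit, for every $q_0$.
\end{proof}

\section{Integrable functions and applications}\label{sec:ext}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:triple}}

Theorem~\ref{thm:jump} and Section~\ref{sec:triple} give both results for bounded inputs. We extend them by truncation, as in \cite[Section~7.1]{GXZ}. Write either average as $A_N(F)=N^{-1}\sum_n\prod_jF_j\circ T_j^n$, with $F_j\in L^{p_j}$ and $\sum1/p_j\le1$, and put $F_j^M=F_j\one_{|F_j|\le M}$. Let $\mathcal I_j$ be the invariant sigma-algebra of $T_j$. Set $[u]_j=\E(|u|^{p_j}\mid\mathcal I_j)^{1/p_j}$, or $[u]_j=\|u\|_\infty$ if $p_j=\infty$. By H\"older's inequality and Birkhoff's theorem, almost everywhere
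$$
 \limsup_{N\to\infty}|A_N(F)-A_N(F^M)|\le\sum_j[F_j-F_j^M]_j\prod_{i\ne j}[F_i]_i.
$$
The right side tends to zero almost everywhere as $M\to\infty$. Hence $A_N(F)$ is almost everywhere Cauchy. \qed

\begin{remark}\label{rem:noninv}
If $S,Q$ commute but are not invertible, the array $(F(S^iQ^jx),G(S^iQ^jx))_{i,j\ge0}$ is stationary. By Kolmogorov's theorem its law extends to a stationary law on arrays indexed by $\Z^2$. The two shifts are invertible, and they produce averages with the same joint distribution. So Theorems~\ref{thm:main} and~\ref{thm:jump} hold for such pairs.
\end{remark}

\subsection{Sharpness and joint ergodicity}

\begin{corollary}\label{cor:solvable}
A finitely generated solvable group is virtually nilpotent if and only if, for each of its probability-preserving actions, each pair $S,Q$ of its elements and all bounded $F,G$, the averages \eqref{eq:B} converge almost everywhere.
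\end{corollary}
\begin{proof}
One direction is Theorem~\ref{thm:main}. A finitely generated solvable group that is not virtually nilpotent has exponential growth \cite{Milnor,Wolf}. By \cite{BL04}, it then has an action, two elements and bounded functions for which \eqref{eq:B} does not converge in $L^2$. By dominated convergence, these averages do not converge almost everywhere.
\end{proof}

\begin{corollary}
Let $S,Q$ generate a nilpotent group, and let $p,q$ be as in Theorem~\ref{thm:main}. Then $B_N(F,G)\to\int F\,d\mu\int G\,d\mu$ almost everywhere for all $F\in L^p$ and $G\in L^q$ if and only if $S\times Q$ is ergodic and the group generated by the $S^{-n}Q^n$, $n\in\Z$, acts ergodically.
\end{corollary}
\begin{proof}
By \cite[Theorem~B]{BL02}, these conditions characterize convergence in $L^2$ to the product of the integrals for all bounded inputs. Apply Theorem~\ref{thm:main} and the truncation estimate above.
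\end{proof}

\end{document}
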